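\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\eps{\varepsilon}
\def\Area{\mathrm{Area}}
\def\Vol{\mathrm{Vol}}
\def\cp{\mathrm{Cap}}
\def\supp{\operatorname{supp}}
\def\gS{g_{\mathrm{Sch}}}
\def\gE{g_{\mathrm{Eucl}}}

\title[Stability for the Penrose inequality in all dimensions]{Stability with optimal rate for the Riemannian Penrose inequality in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Riemannian Penrose inequality is stable in every dimension $n\geq3$. If the mass exceeds the Penrose bound by at most $\delta$, then the Schwarzschild exterior, minus a set of capacity $O(\delta)$, embeds almost isometrically in the manifold. This rate is optimal. Pointed measured Gromov-Hausdorff convergence follows, with the optimal exponent for the area of the excised boundary.
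\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Call $(M^n,g)$, $n\geq3$, \emph{admissible} if it is a complete, orientable, one-ended asymptotically flat manifold with scalar curvature $R_g\geq0$, whose boundary is nonempty, compact and smooth, and has mean curvature $H\leq0$ for the normal pointing into $M$. Let $m=m(g)$ be the ADM mass and $A=A(M,g)$ the infimum of the areas of hypersurfaces enclosing $\partial M$. If $\partial M$ is outer-minimizing, as is the outermost horizon of a $3$-manifold, then $A=\Area(\partial M)$. With $\omega=\Area(\mathbb S^{n-1})$, the Riemannian Penrose inequality reads
\begin{equation}\label{RPI}
m\ \geq\ m_A:=\frac12\Big(\frac A\omega\Big)^{\frac{n-2}{n-1}}.
\end{equation}
It is due to Huisken-Ilmanen \cite{HI} (connected horizons) and Bray \cite{Bray} for $n=3$, to Bray-Lee \cite{BL} for $n\leq7$, and to Bi-Zhu \cite{BZ} for all $n$; see also \cite{OAI}. Equality holds for the Schwarzschild exterior $(X_m,\gS)$ of mass $m$, where $X_m=\{x\in\R^n:|x|^{n-2}\geq m/2\}$.

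The stability problem asks what a small deficit $m-m_A$ says about the geometry. Lee-Sormani \cite{LS} treated rotationally symmetric manifolds and showed that long necks have to be allowed for. Allen \cite{Allen} treated regions foliated by a controlled inverse mean curvature flow. For the positive mass theorem, stability after excising domains of small boundary area was proved by Dong-Song \cite{DS} for $n=3$, and recently by Wang-Zhang \cite{WZ} for all $n$. Building on \cite{DS}, Dong \cite[Theorem 1.1]{Dong} gave the corresponding statement for \eqref{RPI} when $n=3$, without a rate. For general manifolds with a horizon of definite size, we know of no earlier result when $n\geq4$, and of no rate in any dimension.

Our main theorem removes the restriction on the dimension and gives the rate. We write $\hat d_{g,U}$ for the length metric induced by $g$ on a set $U$.

\begin{thm}\label{main}
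Let $n\geq3$, $A_0>0$ and $m_0=m_{A_0}$. Let $(M_i^n,g_i)$ be admissible manifolds with $A_i=A(M_i,g_i)\to A_0$ and $m(g_i)-m_{A_i}\leq\delta_i$, where $0<\delta_i\to0$. Let $\Lambda_i\to\infty$ be any sequence. For all large $i$ there is a connected closed set $N_i\subset M_i$ containing the end, with $\partial N_i=\Sigma_i^{\rm a}\cup\Sigma_i^{\rm s}$, such that $\Sigma^{\rm a}_i$ is connected, $\Area(\Sigma_i^{\rm a})\to A_0$, $\Area(\Sigma_i^{\rm s})\to0$, and
\begin{equation}\label{rate}
\Area(\Sigma_i^{\rm s})\leq\Lambda_i\,\delta_i^{\frac{n-1}{n-2}}.
\end{equation}
Moreover, for any $p_i\in\Sigma_i^{\rm a}$ and $x_o\in\partial X_{m_0}$,
$$
(N_i,\hat d_{g_i,N_i},p_i)\to(X_{m_0},\gS,x_o),\qquad
(\Sigma_i^{\rm a},\hat d_{g_i,\Sigma_i^{\rm a}})\to(\partial X_{m_0},\hat d_{\gS,\partial X_{m_0}})
$$
in the pointed measured and the measured Gromov-Hausdorff topology respectively, for the Riemannian volume and area measures.
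\end{thm}

We deduce this from an estimate for a single manifold, which controls the metric tensor and needs no smallness assumption. Here $\cp$ is the Newtonian capacity in $\R^n$.

\begin{thm}\label{linear}
For $n\geq3$ and $\eps>0$ there is a constant $C(n,\eps)$ with the following property. If $(M^n,g)$ is admissible and $m-m_A\leq\delta$ for some $\delta>0$, then there are a compact set $K\subset X_m$ and a smooth embedding $\Psi:X_m\setminus K\to M$, taking the end onto the end, such that
$$
e^{-\eps}\gS\leq\Psi^*g\leq e^{\eps}\gS,\qquad \cp(K)\leq C(n,\eps)\,\delta .
$$
\end{thm}

The powers of $\delta$ in both theorems are optimal in every dimension (Proposition \ref{optimal}). The boundary may be disconnected, and no spin structure is assumed. The constant $C(n,\eps)$ comes in part from a compactness argument and is not explicit. For the degenerate case of masses tending to zero we refer to \cite{DS,WZ}.

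\subsection*{Outline of the proof}
As in \cite{Dong}, we use the doubling of Bunting and Masood-ul-Alam \cite{BM} and Bray \cite{Bray} to produce a conformal metric of small mass, compare it with $\R^n$, and then identify the conformal factor. For the comparison with $\R^n$ we use the minimal graphs of \cite{WZ}. The other steps differ from those of \cite{Dong}, whose theorems we do not use.

First, the conformal metric has small mass only if the boundary has almost maximal capacity. In \cite{Dong} this is arranged at a late time of Bray's flow. We need a metric that is still close to $g$, and we select one by a penalization in the spirit of Ekeland \cite{Ek}, with competitors modelled on one step of Bray's flow. The result is an inequality, \eqref{crit}, which bounds the capacity of every \emph{part} of the boundary from below.

Second, \cite{Dong} identifies the conformal factor through the Gauss-Bonnet theorem on level sets, which requires $n=3$. We observe instead that the reflection of the double is almost conformal in the Euclidean coordinates. By Liouville's theorem its limit is a M\"obius map, and this determines the factor.

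Third, \eqref{crit} and an iteration of De Giorgi type turn this qualitative convergence into the linear bound.

\section{Preliminaries}

\subsection{Notations}
Put $q=\frac{n-1}{n-2}$ and $\kappa=(n-2)\omega$. The constants $C,c>0$ depend only on $n$ unless other arguments are shown or the context says otherwise. We write $|E|$ for Lebesgue measure, $B_r=\{|x|<r\}$, and $\dot H^1\subset L^{2n/(n-2)}$ for the completion of $C_c^\infty(\R^n)$ in the norm $\|\nabla u\|_2$. An \emph{exterior region} is a closed connected domain with smooth compact boundary that contains a neighborhood of infinity.

\subsection{The Schwarzschild metric}
We have $\gS=(1+\frac m2|x|^{2-n})^{4/(n-2)}\gE$. We usually scale to $m=2$ and write $X=X_2=\{|x|\geq1\}$, so that $\Area(\partial X)=4^q\omega$. Set
$$
v_0=\min\{1,|x|^{2-n}\},\qquad \psi_0=\frac{2v_0}{1+v_0}.
$$
Then $\|\nabla v_0\|_2^2=\kappa$, and $\gS=(1-\psi_0/2)^{-4/(n-2)}\gE$ on $X$.

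\subsection{Asymptotically flat manifolds}
Manifolds are connected. Asymptotic flatness means $g-\gE=O_2(r^{-\tau})$ on the end, where $r=|x|$ and $\tau>\frac{n-2}2$, together with $R_g\in L^1$. The end is \emph{harmonically flat} if $g=U^{4/(n-2)}\gE$ near infinity with $U$ harmonic; then $U=1+\frac m2r^{2-n}+O(r^{1-n})$. An embedding $\Psi$ \emph{takes the end onto the end} if $\Psi(x)\to\infty$ as $|x|\to\infty$ and the complements of large balls are mapped onto neighborhoods of infinity.

By the coarea formula, $A(M,g)$ is the infimum of $\int|\nabla w|$ over compactly supported Lipschitz functions with $w\geq1$ on $\partial M$. It is positive, and it does not decrease when $M$ is replaced by an exterior region. Correcting $w$ in a thin collar shows that every compactly supported Lipschitz $w$ satisfies
\begin{equation}\label{Atest}
\int_M|\nabla w|+\int_{\partial M}(1-w)_+\geq A(M,g).
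\end{equation}

An admissible manifold is \emph{strictly admissible} if it is harmonically flat and $H<0$. Every admissible metric is a uniform limit of strictly admissible ones, with convergence of $m$ and $A$. Indeed, the density construction of Schoen-Yau \cite{SY81}, with a Neumann condition for the conformal factor, gives a harmonically flat end and keeps the sign of $H$. One then multiplies by $(1+t\psi)^{4/(n-2)}$, where $\psi$ is the capacitary potential of $\partial M$ and $t>0$ is small, and applies Hopf's lemma.

We use the two mass inequalities in the following form.

\begin{thm}\label{inputs}
Let $n\geq3$.
\begin{enumerate}
\item \cite{SY79,BW} A complete asymptotically flat $n$-manifold without boundary and with $R\geq0$ has nonnegative mass.
\item \cite{Bray,BL,BZ} A strictly admissible $n$-manifold satisfies \eqref{RPI}.
\end{enumerate}
\end{thm}

For (2), the cited theorems are applied outside the outermost minimizing enclosure of $\partial M$, which has area $A$ and is disjoint from $\partial M$. This form is stated explicitly in \cite[Section 2]{OAI}.

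\subsection{Tools in Euclidean space}
For compact $K\subset\R^n$, let $\cp(K)$ be the infimum of $\int|\nabla u|^2$ over $u\in C_c^\infty$ with $u\geq1$ on $K$. Any $u\in\dot H^1$ which is continuous near $K$ and has $|u|\geq1$ on $K$ may be used as a test function.

\begin{lem}\label{cutoff}
Let $\cp(K)\leq\mu$ with $\mu>0$. There is a bounded smooth open set $Z\supset K$ with $\Area(\partial Z)\leq C\mu^q$. There is a smooth $\chi:\R^n\to[0,1]$, equal to $0$ near $K$ and to $1$ near infinity, with
$$
\int|\nabla\chi|^2+\cp(\supp(1-\chi))\leq C\mu,\quad \int|\nabla\chi|\leq C\mu^q,\quad |\{\chi\neq1\}|\leq C\mu^{\frac n{n-2}}.
$$
\end{lem}
\begin{proof}
Take a test function $u\in C_c^\infty$ with energy at most $2\mu$. The Sobolev inequality gives $|\{u\geq\frac14\}|\leq C\mu^{n/(n-2)}$, so $\int_{\{u\geq1/4\}}|\nabla u|\leq C\mu^q$. Let $\chi$ be a function of $u$ that passes from $1$ to $0$ on $[\frac14,\frac12]$. Let $Z=\{u>t\}$ for a regular value $t\in(\frac14,\frac12)$ chosen by the coarea formula.
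\end{proof}

We also need two classical results.

\emph{Lieb's lemma} \cite{Lieb}. If $u_i$ is bounded in $H^1(\R^n)$ and $|\{|u_i|>c\}|\geq c$ for some fixed $c>0$, then a subsequence of suitable translates of the $u_i$ has a nonzero weak limit.

\emph{Liouville's theorem} \cite{Res}. If $n\geq3$, $B$ is a ball, and $T\in W^{1,n}(B;\R^n)$ satisfies $\|dT\|^n=\det dT$ a.e.\ for the operator norm, then $T$ is constant or the restriction of a M\"obius map.

\section{Capacity of almost critical boundaries}

\begin{defn}
A strictly admissible $(M,g)$ is \emph{$\delta$-critical} if $\log(m/m_A)\leq\delta$ and
\begin{equation}\label{crit}
\frac1{\kappa m}\int_M|\nabla\varphi|^2+\frac1A\int_M|\nabla\zeta|\geq1-\delta
\end{equation}
for all compactly supported Lipschitz $\varphi,\zeta\geq0$ with $\max\{\varphi,\zeta\}\geq1$ on $\partial M$.
\end{defn}

In this section we find an almost critical exterior region in any manifold of small deficit. The first lemma lets us work with smooth boundaries in every dimension. Its smoothing of equidistant sets goes back to Gromov \cite{Gro}, and was applied to the Penrose inequality in \cite{BZ}.

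\begin{lem}\label{envelope}
Let $(M,g)$ be strictly admissible and $\eta>0$. There are an exterior region $M'\subset\operatorname{int}M$ with $H<0$ on $\partial M'$, and a Lipschitz $w:M\to[0,1]$, such that $w=1$ on $\partial M$, $w=0$ on $M'$, and $\int|\nabla w|\leq A(M,g)+\eta$.
\end{lem}
\begin{proof}
Fix a collar of $\partial M$ whose equidistant leaves have $H<-\lambda_0<0$. For $0<\lambda<\lambda_0$, consider $\mathrm{Per}(E)+\lambda\Vol(E)$ on bounded sets containing a neighborhood of $\partial M$, with the perimeter taken in $\operatorname{int}M$. By the divergence theorem, this functional does not increase if we add the collar to $E$, or discard the part of $E$ beyond a fixed large coordinate sphere. So there is a minimizer $E$ containing the collar, and we take its closed representative. For small $\lambda$ we have $\mathrm{Per}(E)\leq A+\eta/2$. It suffices to find $M'$ disjoint from $E$, since $w$ is then obtained by mollifying the indicator of $E$.

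Let $d=\operatorname{dist}(\cdot,E)$ and let $t>0$ be small. Suppose $t<d(y)<3t$, and let $x\in E$ be nearest to $y$. The tangent cones of $E$ at $x$ are minimizing and lie in a half-space, so they are half-spaces. Hence $\partial E$ is smooth near $x$, with $H=-\lambda$ (see \cite{Mag}). Take a small hypersurface in $E$, tangent to $\partial E$ at $x$, whose second fundamental form at $x$ is that of $\partial E$ plus $\frac{\lambda}{2(n-1)}g$. It has no focal point on the closed segment from $x$ to $y$. The normal distance $d_x$ from it is therefore smooth near $y$, and $d_x\geq d$ with equality at $y$. For $t$ small in terms of $\lambda$ and $g$, the Riccati equation gives $\Delta d_x\leq-\lambda/4$ and $\nabla^2d_x\leq 2t^{-1}g$ at $y$. For large $L$, independent of $y$, any $n-1$ eigenvalues of $\nabla^2d_x-L\,dd_x\otimes dd_x$ then have sum at most $-\lambda/4$.

Thus $\varrho=-e^{-Ld}$ is semiconcave on $\{t<d<3t\}$, and it has upper support functions whose Hessians have uniformly negative trace on all hyperplanes. The same bound holds for the absolutely continuous part of $\nabla^2\varrho$, and the singular part is nonpositive. The condition is convex, so it survives mollification in a chart with a smaller constant. It also survives Richberg's gluing by regularized minima (see \cite{Wu,HLP}). So $\varrho$ is a uniform limit of smooth functions whose Hessians have negative trace on all hyperplanes. A regular level of such a function near $\{d=2t\}$ is compact and has $H<0$. Let $M'$ be the closure of the unbounded component of its complement.
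\end{proof}

\begin{prop}\label{select}
Let $(M,g)$ be strictly admissible with $\log(m/m_A)\leq\delta$, where $\delta>0$, and let $0<s\leq\frac12$. There are an exterior region $M'\subset M$ and a metric $g'$ on it such that $(M',g')$ is $(2\delta/s)$-critical and
\begin{equation}\label{class}
g\leq g'\leq e^{\frac{4t}{n-2}}g,\qquad m\leq m(g')\leq e^{2t}m
\end{equation}
for some $t\leq s$.
\end{prop}
\begin{proof}
Let $\mathcal X$ be the set of triples $(M',g',t)$ such that $M'\subset M$ is an exterior region, $(M',g')$ is strictly admissible, $0\leq t\leq1$, and \eqref{class} holds. Write $m'=m(g')$ and $A'=A(M',g')$. By \eqref{RPI},
$$A\leq A(M',g)\leq A'\leq\omega(2e^2m)^q.$$
The isoperimetric inequality of $(M,g)$ then gives $\mathcal V>0$ with $\Vol_g(M\setminus M')\leq\mathcal V$ throughout $\mathcal X$. Define
$$
J(M',g',t)=\log\frac{m'}{m_{A'}}+\frac{2\delta}s\,t-\frac\delta{\mathcal V}\Vol_g(M\setminus M').
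$$
The first term is nonnegative by \eqref{RPI}, so $J\geq-\delta$. Also $J(M,g,0)\leq\delta$. For a small $\tau>0$, to be fixed in terms of $(M,g)$, $\delta$ and $s$, choose a triple with $J\leq\min\{\delta,\inf J+\tau^2\}$. It satisfies $\log(m'/m_{A'})\leq2\delta$ and $t\leq s$. It remains to prove \eqref{crit}. All integrals below refer to $(M',g')$.

We may assume $\varphi\leq1$ and $\int|\nabla\varphi|^2\leq\kappa m'$. Choose a smooth $b\geq0$ on $\partial M'$ which is positive exactly where $\zeta<1$. For $k>0$, let $u$ minimize
$$\int_{M'}|\nabla u|^2+k\int_{\partial M'}b(1-u)^2$$
among functions vanishing at infinity. Then $u$ is smooth and harmonic, $0\leq u\leq1$, and $\partial_\nu u=-kb(1-u)\leq0$ for the normal $\nu$ pointing into $M'$. Write $u=ar^{2-n}+O(r^{1-n})$. Integrating by parts and comparing with $\varphi$, which equals $1$ where $b>0$, we get
\begin{equation}\label{flux}
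\kappa a=\int|\nabla u|^2+k\int_{\partial M'} b(1-u)^2\leq\int|\nabla\varphi|^2\leq\kappa m'.
\end{equation}
In particular $u\to1$ in measure on $\{b>0\}$ as $k\to\infty$. Fix $k$ so large that $\int_{\partial M'}(1-u-\zeta)_+\leq\tau A'$.

The metric $g''=(1+\tau u)^{4/(n-2)}g'$ is strictly admissible, with mass $m'+2\tau a\leq e^{2\tau}m'$. Lemma \ref{envelope}, applied to $(M',g'')$ with $\eta=\tau^2A'$, gives a region $M''$ and a function $w$. Then $(M'',g'',t+\tau)\in\mathcal X$. With $\theta=\min\{1,\frac1{A'}\int u|\nabla w|\}$,
$$
A(M'',g'')\geq A(M',g'')\geq\int(1+\tau u)^{2q}|\nabla w|-\tau^2A'\geq A'(1+2q\tau\theta-\tau^2).
$$
Put $z=\Vol_g(M'\setminus M'')$. Comparing the values of $J$ on the two triples gives
$$
-\tau^2\leq\frac{2\tau a}{m'}-2\tau\theta+C\tau^2+\frac{2\delta\tau}s-\frac{\delta z}{\mathcal V}.
$$
Next apply \eqref{Atest} to $uw+\zeta$. Since $w=0$ on $M''$, \eqref{flux} and the Cauchy-Schwarz inequality give $\int w|\nabla u|\leq C_0A'\sqrt z$, where $C_0$ depends only on $(M,g)$. Hence
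$$
\theta\geq1-\frac1{A'}\int|\nabla\zeta|-\tau-C_0\sqrt z.
$$
The last two displays yield
$$
\frac a{m'}+\frac1{A'}\int|\nabla\zeta|\geq1-\frac\delta s-C\tau-C_0\sqrt z+\frac{\delta z}{2\tau\mathcal V}
\geq1-\frac\delta s-\Big(C+\frac{C_0^2\mathcal V}{2\delta}\Big)\tau.
$$
Fix $\tau\leq\frac12$ so that the last term is at most $\delta/s$, and use \eqref{flux}.
\end{proof}

\section{Minimal graph coordinates for the conformal metric}\label{coordinates}

An \emph{$\eps$-chart} of $(W,h)$ is a smooth embedding $\Psi:\R^n\setminus K\to W$, with $K$ compact, which takes the end onto the end and satisfies $e^{-\eps}\gE\leq\Psi^*h\leq e^\eps\gE$. The next statement is a version of \cite[Theorem 1.2]{WZ} with capacity in place of area. The argument up to \eqref{Q} is that of Wang-Zhang.

\begin{prop}\label{chart}
Let $(W^n,h)$ be complete, orientable and without boundary, with $R_h\geq0$ and a single end, which is harmonically flat. For $0<\eps\leq1$ it has an $\eps$-chart with $\cp(K)\leq C\eps^{-2}m(h)$.
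\end{prop}
\begin{proof}
By \cite[Theorem 3.1 and Lemma 3.3]{WZ}, there are $\lambda=\lambda(n)\in(0,1]$ and smooth solutions $u_1,\dots,u_n$ of the minimal graph equation on $W$ with
$$
u_j=\lambda x^j+w_j+O_{3,\alpha}(r^{\frac94-n}),\qquad|\partial^kw_j|\leq C_k\,m(h)\,r^{3-n-k}.
$$
Let $\vartheta_j=(1+|du_j|^2)^{-1/2}$, $\bar h_j=h+du_j^2$ and $\tilde h_j=\vartheta_j^{2/(n-1)}\bar h_j$. The Gauss and Jacobi equations give \cite[Section 4]{WZ}
$$
R_{\tilde h_j}=\vartheta_j^{-\frac2{n-1}}\Big(R_h+|\vartheta_j\nabla^2u_j|^2_{\bar h_j}+\frac n{n-1}|d\log\vartheta_j|^2_{\bar h_j}\Big).
$$
The expansions give $R_{\tilde h_j}=O(r^{2-2n})$ and $|\partial\tilde h_j|\leq(Cm(h)+o(1))r^{1-n}$. So $\tilde h_j$ is asymptotically flat after a linear change of coordinates, with mass at most $Cm(h)$. Let $0<\phi_j\leq1$, with $\phi_j\to1$ at infinity, be the factor for which $\phi_j^{4/(n-2)}\tilde h_j$ is scalar flat. Theorem \ref{inputs}(1) for this metric says that
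$$
\int_{(W,\tilde h_j)}4q|\nabla\phi_j|^2+R_{\tilde h_j}\phi_j^2\leq2(n-1)\omega\, m(\tilde h_j)\leq Cm(h).
$$
Put $\Phi=\lambda^{-1}(u_1,\dots,u_n)$ and $Q=|(\langle d\Phi^j,d\Phi^k\rangle_h)_{jk}-I|+\sum_j(1-\phi_j)$. Then $Q\to0$ at infinity. On $\{Q\leq\frac12\}$ the metrics above are uniformly equivalent and $\phi_j\geq\frac12$, so
\begin{equation}\label{Q}
\int_{\{Q\leq1/2\}}|\nabla Q|^2\leq Cm(h).
\end{equation}

The map $\Phi$ is proper, and it is a diffeomorphism over the complement of a large ball. Let $\eta=\min\{1,(2-4Q/\eps)_+\}$. On $\supp\eta$ we have $e^{-\eps}h\leq\Phi^*\gE\leq e^\eps h$. Hence, locally in $y\in\R^n$, the preimages of $y$ in $\supp\eta$ lie on finitely many disjoint smooth sections of $\Phi$. List the values of $\eta$ at these preimages, add two zeros, and let $\eta_1(y)\geq\eta_2(y)$ be the two largest entries. Both functions are locally Lipschitz, and $\eta_1-\eta_2=1$ near infinity. By the area formula and \eqref{Q},
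$$
\int_{\R^n}|\nabla(\eta_1-\eta_2)|^2\leq C\int_W|\nabla\eta|^2\leq C\eps^{-2}m(h).
$$
This bounds the capacity of $K=\{\eta_1=\eta_2\}$. For $y\notin K$, let $\Psi(y)$ be the unique preimage at which $\eta$ is largest. Locally $\Psi$ is one of the smooth sections, and it is injective because $\Phi\circ\Psi$ is the identity.
\end{proof}

Now let $(M,g)$ be strictly admissible with $m=2$. Let $\psi$ be the harmonic function with $\psi=1$ on $\partial M$ and $\psi=\mathcal Cr^{2-n}+O(r^{1-n})$ at infinity, so that $\int|\nabla\psi|^2=\kappa\mathcal C$. On the double of $M$, with reflection $\sigma$, set
$$
f=1-\psi/2\ \text{ on }M,\qquad f\circ\sigma=1-f,\qquad h=f^{\frac4{n-2}}g,\qquad V=\frac{1-f}f.
$$
By the Kelvin transform, $h$ extends smoothly over a point $o$ added at the second end. The resulting manifold $(W,h)$ has one harmonically flat end, of mass $m(h)=2-\mathcal C$. We use the smooth structure given by the Gaussian collars of $h$ along $\partial M$, in which $\sigma$ is $C^1$. The function $V$ is weakly $h$-harmonic on $W\setminus\{o\}$, we have $M=\{V\leq1\}$, and
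\begin{equation}\label{sym}
V\circ\sigma=\frac1V,\qquad\sigma^*h=V^{\frac4{n-2}}h,\qquad\int_{\{V<L\}}|\nabla V|_h^2\,\mathrm{dvol}_h=\frac{\kappa\mathcal C L}2 .
\end{equation}

Away from $\partial M$ we have $R_h\geq0$. Since $f$ is $C^1$ and $H<0$, the $h$-mean curvature of $\partial M$ computed from inside is at least that computed from outside. By Miao's smoothing and conformal correction \cite[Sections 3 and 4]{Miao}, $h$ is therefore a uniform limit of smooth harmonically flat metrics with $R\geq0$ whose masses tend to $m(h)$. Thus $\mathcal C\leq2$, and Proposition \ref{chart} holds for $(W,h)$ with $m(h)$ replaced by any positive upper bound for it.

Fix an $\eps$-chart $\Psi$ of $(W,h)$ with $\eps\leq1$, and $\mu>0$ with $\cp(K)\leq\mu$. Adding a point to $K$, we assume that $\Psi$ omits $o$. With $\chi$ from Lemma \ref{cutoff}, put
$$
v=V\circ\Psi,\qquad\bar v=\max\{\min\{v,1\},1-\chi\},\qquad\bar\psi=\frac{2\bar v}{1+\bar v},\qquad F=\{\bar v=1\},
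$$
where $\bar v=1$ on $K$. The functions $\bar v,\bar\psi$ are Lipschitz on $\R^n$ and tend to zero at infinity. Where $\chi=1$ and $v\leq1$ we have $\bar\psi=\psi\circ\Psi$. Let $\E$ be the Dirichlet form on $\R^n$ of the measurable metric equal to $\Psi^*g$ on $\Psi^{-1}(M)$ and to $\gE$ elsewhere. Its ellipticity constants depend only on $n$, because $g=(1+V)^{4/(n-2)}h$. The energy of a maximum or minimum of two functions is at most the sum of their energies, so
\begin{equation}\label{upper}
\int|\nabla\bar v|^2\leq(1+C\eps)\kappa+C\mu,\qquad\E(\bar\psi)\leq2\kappa+C\mu.
\end{equation}

\begin{defn}
These data form a \emph{$(\mu,\eps)$-configuration} if $\mu\leq\eps$ and $(M,g)$ is $\mu$-critical.
\end{defn}

If $(M,g)$ is $\delta$-critical with $m=2$, then \eqref{crit} with $\zeta=0$ gives $m(h)\leq2\delta$. Consequently
\begin{equation}\label{exists}
\text{$(M,g)$ has a $(C\eps^{-2}\delta,\eps)$-configuration whenever $C\delta\leq\eps^3\leq 1$.}
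\end{equation}

\begin{lem}
In a $(\mu,\eps)$-configuration, let $\varphi,\zeta\geq0$ be Lipschitz on $\R^n$, with $\varphi\to0$ at infinity, $\zeta$ compactly supported, and $\max\{\varphi,\zeta\}\geq1$ on $F$. Then
\begin{equation}\label{crit2}
\frac{\E(\varphi)}{2\kappa}+\frac{1+C\eps}\omega\int_{\R^n}|\nabla\zeta|\geq1-C\mu.
\end{equation}
\end{lem}
\begin{proof}
Using $(\varphi-t)_+/(1-t)$ with $t\to0$, we may assume that $\varphi$ has compact support. Lemma \ref{cutoff} gives a compactly supported $\zeta'\geq0$ equal to $1$ on $\supp(1-\chi)$, with $\int|\nabla\zeta'|\leq C\mu^q\leq C\mu$. Transfer $\min\{\varphi,\chi\}$ and $\min\{1,\zeta+\zeta'\}$ to $W$ by $\Psi$, and extend them by $0$ and $1$ respectively. Their restrictions to $M$ are allowed in \eqref{crit}. Now use $g\leq2^{4/(n-2)}h$ on $M$ and $A\geq e^{-q\mu}4^q\omega$.
\end{proof}

\section{$W^{1,2}$-convergence of the conformal factors}

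\begin{prop}\label{qual}
For $\theta>0$ there is $\eps_1(\theta)>0$ such that every $(\mu,\eps)$-configuration with $\eps\leq\eps_1$ satisfies $\|\nabla(\bar v-v_0)\|_2\leq\theta$ after a translation of the chart.
\end{prop}

Throughout this section we consider $(\mu_i,\eps_i)$-configurations with $\eps_i\to0$. We pass to subsequences freely, and constants may depend on anything except $i$. Write $\Omega_i=\R^n\setminus K_i$.

By \eqref{sym}, $\chi_i\min\{v_i,L\}$ is bounded in $\dot H^1$ for each $L$. Also $|\{\chi_i\neq1\}|\to0$. So, after any translations of the charts, a subsequence of $v_i$ converges a.e.\ to some $v:\R^n\to[0,\infty]$. We call such a $v$ a \emph{limit}, and write $\bar v_\infty=\min\{v,1\}$. Both $\nabla\bar v_i$ and $\chi_i\nabla\min\{v_i,1\}$ converge weakly in $L^2$ to $\nabla\bar v_\infty$, and $\bar v_\infty\in\dot H^1$.

The function $\min\{v_i,1\}$ is superharmonic on $\Omega_i$ for $\Psi_i^*h_i$. Test this with $\chi_i\phi$, where $0\leq\phi\in C_c^\infty$. As $\|\nabla\chi_i\|_2\to0$, we find that $\bar v_\infty$ is superharmonic on $\R^n$. Thus a nonzero limit has a positive lower bound on every ball.

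\begin{lem}\label{rigid}
Every nonzero limit has the form $v=(\rho/|x-x_0|)^{n-2}$ with $\rho>0$.
\end{lem}
\begin{proof}
The map $T_i=\Psi_i^{-1}\circ\sigma_i\circ\Psi_i$ is a $C^1$ involution of the open set $O_i\subset\Omega_i$ on which it is defined. By \eqref{sym},
\begin{equation}\label{conf}
v_i\circ T_i=1/v_i,\qquad e^{-2\eps_i}v_i^{\frac4{n-2}}\gE\leq T_i^*\gE\leq e^{2\eps_i}v_i^{\frac4{n-2}}\gE.
\end{equation}
For a Lipschitz function $u$ on $\R^n$ with $\supp u\subset\Omega_i$, let $u^*=u\circ T_i$ on $O_i$ and $u^*=0$ elsewhere. It is locally Lipschitz on $\Omega_i$, since $\Psi_i(\supp u)$ is closed in $W_i$. By \eqref{conf},
\begin{equation}\label{pull}
\int_{\Omega_i}v_i^2|\nabla u^*|^2\leq C\int|\nabla u|^2.
\end{equation}
Given a ball $B$, choose $t>0$ with $\bar v_\infty\geq3t$ on $B$, and set $\xi_i=\chi_i\min\{1,(v_i/t-1)_+\}$. Then $\xi_i$ is bounded in $H^1(B)$, and
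\begin{equation}\label{xi}
|B\cap\{\xi_i\neq1\}|\to0,\qquad\text{hence}\qquad\int_B|\nabla\xi_i|\to0.
\end{equation}

\emph{Step 1: $\chi_i^*\to1$ locally in measure.} In other words, the reflection does not send a substantial part of the chart out of the chart. Take $B$ so large that $\bar v_\infty$ is not constant on it. By \eqref{pull} and \eqref{xi}, $\nabla(\xi_i\chi_i^*)\to0$ in $L^1(B)$. So $\chi_i^*$ subconverges in measure on $B$ to a constant $c_0$.

Extend $\tilde\chi_i=\chi_i\circ\Psi_i^{-1}$ by zero to $W_i$. The function $z_i=\tilde\chi_i-\tilde\chi_i\circ\sigma_i$ vanishes on $\partial M_i$. Test $\Delta_{h_i}V_i=0$ on $M_i$ with $z_i^2(V_i-s)_+$, and let $s\to0$. With \eqref{sym} this gives, in the metric $h_i$,
$$
\int_{M_i}z_i^2|\nabla V_i|^2\leq4\int_{M_i}V_i^2|\nabla z_i|^2\leq8\int_{W_i}|\nabla\tilde\chi_i|^2\to0.
$$
Hence $(\chi_i-\chi_i^*)\chi_i\nabla\min\{v_i,1\}\to0$ in $L^2$. Its weak limit on $B$ is $(1-c_0)\nabla\bar v_\infty$, so $c_0=1$.

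\emph{Step 2: centering the target.} Choose $\phi\in C_c^\infty(\R^n)$ and $\beta\in C_c^\infty((0,1))$, with values in $[0,1]$, such that $\phi\,\beta(v)\not\equiv0$. Put $u_i=\phi\chi_i\beta(v_i)$ and $w_i=\chi_iu_i^*$. Where $w_i\neq0$ we have $1\leq v_i\leq C$. By \eqref{conf} and \eqref{pull}, $w_i$ is bounded in $H^1(\R^n)$. By Step 1, $w_i^*=\chi_i^*u_i\to\phi\,\beta(v)$ in measure, so $|\{w_i>c\}|\geq c$. Lieb's lemma gives points $b_i$ and a radius $R$ with $|\{w_i>0\}\cap(b_i+B_R)|\geq c$.

Since $v_i\geq1$ on this set, $v_i(\cdot+b_i)$ has a nonzero limit $v'$. Define $\tilde T_i=T_i-b_i$ on $O_i$ and $\tilde T_i=\infty$ elsewhere. Applying $T_i$ to the same set shows that
\begin{equation}\label{finite}
|\{x\in\supp\phi:|\tilde T_i(x)|\leq R\}|\geq c.
\end{equation}

\emph{Step 3: the limit map.} Let $B,B'$ be any balls. As $v$ and $v'$ are both nonzero, we can choose $t$ so that \eqref{xi} holds on $B$ and on $b_i+B'$. The function $\eta_i=\xi_i\xi_i^*$ is Lipschitz and supported in $O_i\cap\{t\leq v_i\leq1/t\}$, where $dT_i$ and its inverse are uniformly bounded. Also the Jacobian of $T_i$ is bounded below on $\{\xi_i=1\}$. Changing variables by the injective map $T_i$, we obtain for $U_i=B\cap\tilde T_i^{-1}(B')$
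$$
|U_i\cap\{\eta_i\neq1\}|\to0,\qquad\int_{U_i}|\nabla\eta_i|\to0.
$$
Let $\Theta\in C_c^\infty(B')$ and $\gamma_i=\eta_i\Theta(\tilde T_i)$. On $B$, the difference $\gamma_i-\Theta(\tilde T_i)$ tends to zero in measure, and
\begin{equation}\label{gamma}
d\gamma_i=\eta_i\,d\Theta(\tilde T_i)\circ dT_i+o(1)\quad\text{in }L^1(B),
\end{equation}
where the first term is uniformly bounded. So $\Theta(\tilde T_i)$ subconverges a.e.\ on $B$ to a Lipschitz function.

By a diagonal argument, $\tilde T_i$ converges a.e.\ to a map $T:\R^n\to\R^n\cup\{\infty\}$ such that $\Theta\circ T$ is locally Lipschitz for every $\Theta\in C_c^\infty(\R^n)$. Thus $T$ is continuous, and it is locally Lipschitz on the open set $O=T^{-1}(\R^n)$. By \eqref{finite}, $O\neq\emptyset$.

\emph{Step 4: conformality.} Take $B\Subset O$, and $0\leq\Theta\leq1$ equal to $1$ near $T(\bar B)$. By \eqref{gamma}, $\gamma_i\to1$ in $W^{1,1}(B)$. For any indices $j_1,\dots,j_k$,
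$$
\gamma_i\,dT_i^{j_1}\wedge\dots\wedge dT_i^{j_k}=d\big(\gamma_i\tilde T_i^{j_1}\,dT_i^{j_2}\wedge\dots\wedge dT_i^{j_k}\big)+o(1)\quad\text{in }L^1(B).
$$
By induction on $k$, the left side converges weakly-$*$ in $L^\infty(B)$ to $dT^{j_1}\wedge\dots\wedge dT^{j_k}$. The gradient of $\gamma_i\operatorname{sgn}\det dT_i$ tends to zero in $L^1(B)$, so this function subconverges to a constant $\pm1$. The cases $k=1$ and $k=n$, together with \eqref{conf}, now give
$$
\|dT\|\leq v^{\frac2{n-2}},\qquad\pm\det dT=v^{\frac{2n}{n-2}}>0\qquad\text{a.e.\ in }B.
$$
Hence $\|dT\|=v^{2/(n-2)}$, and $T|_B$ is a M\"obius map by Liouville's theorem.

On a component of $O$, then, $T$ agrees with a single M\"obius map. By continuity this map sends each boundary point of the component to $\infty$. So the component is $\R^n$ minus at most one point, and $v^{2/(n-2)}$ is either a positive constant or $\rho^2|x-x_0|^{-2}$. Constants are excluded because $\bar v_\infty\in\dot H^1$.
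\end{proof}

\begin{proof}[Proof of Proposition \ref{qual}]
It suffices to show that, for any sequence as above, a subsequence of translates of $\bar v_i$ converges strongly to $v_0$. Apply \eqref{crit2} with $\varphi=0$ and $\zeta=(2\bar v_i-1)_+$. With \eqref{upper} and the Cauchy-Schwarz inequality, this gives $|\{\bar v_i>\frac12\}|\geq c$. Lieb's lemma for $(\bar v_i-\frac14)_+$ provides a nonzero limit. By Lemma \ref{rigid} we may take it to be $(\rho/|x|)^{n-2}$. Then $\|\nabla\bar v_\infty\|_2^2=\kappa\rho^{n-2}$, so $\rho\leq1$ by \eqref{upper}.

To prove $\rho\geq1$, fix $\rho<r<R$ and put $2t=1-(\rho/r)^{n-2}$. Let $\phi_R=\min\{1,(|x|/R-1)_+\}$, and let $\zeta_0\geq0$ be Lipschitz, compactly supported and equal to $1$ on $B_r$. The functions
$$
\varphi_i=\phi_R\bar\psi_i,\qquad\zeta_i=\zeta_0+t^{-1}(1-\phi_{2R})(\bar v_i-\bar v_\infty-t)_+
$$
are allowed in \eqref{crit2}. The difference $\zeta_i-\zeta_0$ is bounded in $H^1$ and vanishes outside sets of measure tending to zero. So $\int|\nabla\zeta_i|\to\int|\nabla\zeta_0|$, which can be made arbitrarily close to $\omega r^{n-1}$.

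On $\{\chi_i=1\}$, the $\E_i$-energy density of $\bar\psi_i$ is $(4+o(1))|\nabla\log(1+\bar v_i)|^2$. By lower semicontinuity, the $\E_i$-energy of $\bar\psi_i$ in $B_R$ is in the limit at least
$$
4\int_{B_R}|\nabla\log(1+\bar v_\infty)|^2=2\kappa\rho^{n-2}-O(R^{2-n}).
$$
Moreover $\lim_i\|\bar\psi_i\nabla\phi_R\|_2^2=O(R^{2-n})$. By \eqref{upper},
$$\limsup_{R\to\infty}\,\limsup_{i\to\infty}\E_i(\varphi_i)\leq2\kappa(1-\rho^{n-2}).$$
Letting $r\to\rho$, we get from \eqref{crit2} that $1-\rho^{n-2}+\rho^{n-1}\geq1$. Thus $\rho=1$. Now $\bar v_i\rightharpoonup v_0$ and $\limsup\|\nabla\bar v_i\|_2^2\leq\kappa=\|\nabla v_0\|_2^2$, so the convergence is strong.
\end{proof}

\section{Linear estimate of the exceptional set}

Proposition \ref{qual} still allows small parts of the boundary to lie far from the unit sphere. The mass of $h$ does not control their capacity, but \eqref{crit2} does.

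\begin{prop}\label{quant}
For $0<\alpha<\frac1{10}$ there is $\eps_2(\alpha)\in(0,\alpha]$ such that in every $(\mu,\eps_2)$-configuration, after a translation, the compact set
$$
K'=\{x:|x|\geq1+2\alpha,\ |\bar\psi-\psi_0|\geq\alpha/2\}
$$
satisfies $\cp(K')\leq C(\alpha)\mu$.
\end{prop}
\begin{proof}
Let $\theta=\theta(\alpha)$ be small, take $\eps_2\leq\eps_1(\theta)$, and translate as in Proposition \ref{qual}. Put $\beta(r)=\cp(F\setminus B_r)$. On $F\setminus B_{1+\alpha/2}$ we have $\bar v-v_0\geq\alpha/3$, so
$$\beta(1+\alpha/2)\leq\beta_0:=9\theta^2\alpha^{-2}.$$

For $1\leq r\leq2$, let $P_r$ minimize $\E$ on the closure in $\dot H^1$ of the affine space of compactly supported Lipschitz functions equal to $1$ on $F\cap\bar B_r$. This closure contains $\bar\psi$, so $\E(\bar\psi-P_r)=\E(\bar\psi)-\E(P_r)$. In \eqref{crit2}, let $\varphi$ approach $P_r$, and let $1-\zeta$ be the cutoff of Lemma \ref{cutoff} for the set $F\setminus B_r$ and the bound $\beta(r)+\mu$. We obtain $\E(P_r)\geq2\kappa-C(\mu+\beta(r)^q)$. By \eqref{upper},
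\begin{equation}\label{pyth}
\E(\bar\psi-P_r)\leq C(\mu+\beta(r)^q).
\end{equation}

We have $0\leq P_r\leq1$, and $P_r$ solves a uniformly elliptic equation in divergence form on $\{|x|>r\}$. So the De Giorgi-Nash-Moser estimates apply \cite[Chapter 8]{GT}. Since $\|P_r\|_{2n/(n-2)}\leq C$, local boundedness gives $P_r\leq\frac12$ outside a ball of radius $C$. Harnack's inequality along a chain of $O(1+\log\frac1d)$ balls then gives $1-P_r\geq c\,d^{p/2}$ on $\{|x|\geq r+d\}$, for $0<d\leq1$ and some $p=p(n)>0$. As $\bar\psi=1$ on $F$, \eqref{pyth} implies
\begin{equation}\label{iter}
\beta(r+d)\leq C_1d^{-p}(\mu+\beta(r)^q).
\end{equation}

Define
$$\beta_k=2^{-k}\beta_0,\qquad d_k=\big(2C_1(\mu/\beta_k+\beta_k^{q-1})\big)^{1/p},\qquad r_k=1+\frac\alpha2+\sum_{j<k}d_j.$$
Because $q>1$, the sum of the $d_k$ over all $k$ with $\beta_k\geq\Lambda\mu$ is at most $C(\Lambda^{-1/p}+\beta_0^{(q-1)/p})$. Choose $\Lambda=\Lambda(\alpha)$ large and $\theta$ small, so that this is at most $\alpha/2$ and $\beta_0\leq1$. By \eqref{iter} and induction, $\beta(r_k)\leq\beta_k$ and $r_k\leq1+\alpha$, up to and including the first $k$ with $\beta_k<\Lambda\mu$. Hence $\beta(1+\alpha)\leq\Lambda\mu$. By \eqref{pyth}, $P=P_{1+\alpha}$ satisfies
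$$
\|\nabla(\bar\psi-P)\|_2^2\leq C(\alpha)\mu.
$$

It follows that $\|P-\psi_0\|_{2n/(n-2)}\leq C(\alpha)\sqrt\mu+C\theta$. On $\{|x|\geq1+2\alpha\}$ the function $P-\psi_0$ has a H\"older bound depending only on $n$ and $\alpha$. So $|P-\psi_0|\leq\alpha/4$ there, once $\theta$ and $\eps_2\geq\mu$ are small in terms of $\alpha$. Then $|\bar\psi-P|\geq\alpha/4$ on $K'$, and $4(\bar\psi-P)/\alpha$ is the required test function.
\end{proof}

\section{Proof of main theorems}

\begin{proof}[Proof of Theorem \ref{linear}]
Mass and capacity scale in the same way. After approximation and scaling, we may thus assume that $(M,g)$ is strictly admissible with $m=2$ and $m-m_A\leq2\delta$. It suffices to find, for each $0<\alpha<\frac1{10}$, an embedding with distortion $e^{C\alpha}$ and $\cp(K)\leq C(\alpha)\delta$.

Suppose first that $\delta\leq\delta_0$, where $\delta_0=\delta_0(\alpha)$ is small. Then $\log(m/m_A)\leq2\delta$. Proposition \ref{select} with $s=\alpha$ gives a $(4\delta/\alpha)$-critical $(M',g')$. After scaling $g'$ to have mass $2$, we still have $e^{-C\alpha}g\leq g'\leq e^{C\alpha}g$. By \eqref{exists}, $(M',g')$ has a $(\mu,\eps_2(\alpha))$-configuration with $\mu=C(\alpha)\delta$. By Proposition \ref{quant}, the set $K''=K'\cup\supp(1-\chi)$ has capacity at most $C(\alpha)\delta$.

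On $\{|x|\geq1+2\alpha\}\setminus K''$ we have $\bar\psi<\psi_0+\alpha/2\leq1$. So $\Psi$ maps this set into $\operatorname{int}M'$, and there
$$\Psi^*g'=(1-\bar\psi/2)^{-\frac4{n-2}}\Psi^*h$$
lies between $e^{-C\alpha}\gS$ and $e^{C\alpha}\gS$. The map $x\mapsto\Psi((1+2\alpha)x)$ is the required embedding.

If $\delta>\delta_0$, apply the doubling of Section \ref{coordinates} to $(M,g)$ itself. Since $m(h)\leq2$, there is an $\alpha$-chart with $\cp(K)\leq C(\alpha)$. By \eqref{upper}, the set $\{\bar v\geq\alpha\}\cup\{v_0\geq\alpha\}$ has capacity at most $C(\alpha)\leq C(\alpha)\delta/\delta_0$. Outside it, $\Psi$ maps into $M$, and both $\Psi^*g$ and $\gS$ are within a factor $e^{C\alpha}$ of $\gE$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Since $m(g_i)\to m_0>0$, we may scale all masses to $2$. Fix $0<\eps<1$, and take $K_i,\Psi_i$ from Theorem \ref{linear}. Lemma \ref{cutoff} gives smooth open sets $Z_i\supset K_i$ with $\Area(\partial Z_i)\leq C(\eps)\delta_i^q$. By Sard's theorem and the coarea formula, some sphere $\{|x|=r_i\}$ with $1<r_i<1+\eps$ meets $\partial Z_i$ transversally in a set of $(n-2)$-measure at most $C(\eps)\delta_i^q$. Replace $\Psi_i(x)$ by $\Psi_i(r_ix)$ and $Z_i$ by $Z_i/r_i$. Now $\Psi_i$ is defined on a neighborhood of $X\setminus Z_i$ in $\R^n$, with distortion at most $e^{C\eps}$.

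For large $i$, Proposition \ref{length} gives sets $Y_i\subset X\setminus Z_i$ and $D_i=Y_i\cap\partial X$. Put
$$
N_i=\Psi_i(Y_i),\qquad\Sigma_i^{\rm a}=\Psi_i(D_i),\qquad\Sigma_i^{\rm s}=\Psi_i(\partial Y_i\setminus D_i).
$$
Then $N_i$ is closed, connected and contains the end, $\partial N_i=\Sigma^{\rm a}_i\cup\Sigma^{\rm s}_i$, the set $\Sigma_i^{\rm a}$ is connected, and
\begin{equation}\label{final}
\Area(\Sigma_i^{\rm s})+\Area(\partial X\setminus D_i)+\Vol(X\setminus Y_i)\leq C(\eps)\delta_i^q.
\end{equation}
Let $d$ be the distance of $(X,\gS)$, which restricts to the length metric of $\partial X$. Under $\Psi_i^{-1}$, the length metrics of $N_i$ and $\Sigma_i^{\rm a}$ differ from $d$ by at most $C\eps(1+d)$. Their images are $\eps$-dense in $X$ and $\partial X$. The volume and area elements agree with those of $\gS$ up to a factor $e^{C\eps}$.

Let $\eps=\eps_i\to0$ so slowly that the construction applies, $C(\eps_i)=o(\Lambda_i)$ and $C(\eps_i)\delta_i^q\to0$. Compose $\Psi_i^{-1}$ with a rotation so that it sends $p_i$ to $x_o$. These maps are the required Gromov-Hausdorff approximations. The bound \eqref{rate}, the convergence of the measures and $\Area(\Sigma^{\rm a}_i)\to A_0$ all follow from \eqref{final}.
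\end{proof}

\begin{prop}\label{optimal}
For each $n\geq3$ there is a sequence as in Theorem \ref{main} with the following property. If $N_i\subset M_i$ are closed sets containing the end, $\partial N_i=\Sigma_i^{\rm a}\cup\Sigma_i^{\rm s}$ (including any part on $\partial M_i$), and the $\Sigma_i^{\rm a}$ have uniformly bounded diameter, then $\Area(\Sigma_i^{\rm s})\geq c\,\delta_i^q$ for large $i$. Consequently, for small $\eps$, the bound in Theorem \ref{linear} cannot be replaced by $o(\delta)$.
\end{prop}
\begin{proof}
Take $\rho_i\to0$ and $|z_i|\to\infty$, and consider the Brill-Lindquist metrics
$$
g_i=\big(1+|x|^{2-n}+\rho_i^{n-2}|x-z_i|^{2-n}\big)^{\frac4{n-2}}\gE
$$
on $M_i=\R^n\setminus(B_{1/2}\cup(z_i+B_{\rho_i/2}))$. They are scalar flat with mass $2+2\rho_i^{n-2}$. On both boundary spheres, $H$ is a positive multiple of $1-2^{n-2}+o(1)<0$. Every enclosing hypersurface surrounds the origin, and $g_i$ dominates the Schwarzschild metric of mass $2$ on $\R^n\setminus\{0\}$. So $A_i\geq4^q\omega$, and we can take $\delta_i=2\rho_i^{n-2}$. By \eqref{RPI}, $A_i\to4^q\omega$.

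One of the centers $0,z_i$ is at distance at least $|z_i|/3$ from $\Sigma_i^{\rm a}$, so at least half of the rays from it miss $\Sigma_i^{\rm a}$. Each of these rays meets $\Sigma_i^{\rm s}$, at distance at least $\rho_i/2$ from the center. Radial projection gives $\Area(\Sigma_i^{\rm s})\geq\frac\omega2(\rho_i/2)^{n-1}=c\,\delta_i^q$.

Finally, if $\cp(K_i)=o(\delta_i)$ for a fixed small $\eps$, then the preceding proof would produce such sets $N_i$ with $\Area(\Sigma_i^{\rm s})=o(\delta_i^q)$.
\end{proof}

The same lower bound holds for the exteriors of the outermost minimizing enclosures in these examples, since they are subsets of $M_i$ with the same $m$ and $A$.

\appendix
\section{Length metrics up to the boundary}

We prove a version of the excision theorems in \cite[Section 4]{DS} and \cite[Appendix A]{Dong} which loses only a constant factor in area and also controls the boundary. The final cut along a distance function is taken from \cite{DS}. Lengths and measures refer to $\gS$. We write $d$ for the distance of $X$, and $S=\partial X$.

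\begin{prop}\label{length}
For $\eps>0$ there is $a_0(\eps)>0$ with the following property. Let $Z\subset\R^n$ be a bounded smooth open set whose boundary is transversal to $S$. Suppose that $\Gamma=\partial Z\cap X$ satisfies $\mathcal H^{n-1}(\Gamma)+\mathcal H^{n-2}(\Gamma\cap S)\leq a$, where $0<a\leq a_0$. Then there is a closed set $Y\subset X\setminus Z$, with $X\setminus Y$ bounded, such that $Y$ and $D=Y\cap S$ are $\eps$-dense in $X$ and $S$,
$$
\hat d_Y\leq(1+\eps)d+\eps,\qquad\hat d_D\leq(1+\eps)d+\eps,
$$
and $\Area(\partial Y\setminus D)+\Area(S\setminus D)+\Vol(X\setminus Y)\leq C(\eps)a$.
\end{prop}
\begin{proof}
The double of $X$ has bounded geometry, $S$ is totally geodesic, and the radial projection $\pi:X\to S$ is $1$-Lipschitz. So nearby points of $X$ are joined by a unique minimizing segment $[x,y]\subset X$. It lies in $S$ if both endpoints do, and it misses $S$ if neither does. Fix a small $\ell=\ell(\eps)$.

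Choose a maximal $\ell^2$-separated set $\{z_j\}_{j\in J_0}$ in $S$, and extend it to a maximal $\ell^2$-separated set $\{z_j\}_{j\in J}$ in $X$. Pick points $x_j\in B_d(z_j,\ell^2)\setminus S$ independently and uniformly at random, and put $y_j=\pi(x_j)$ for $j\in J_0$. The laws of $x_j$ in $X$ and of $y_j$ in $S$ have densities at most $C(\ell)$. Let $G$ be the union of the segments $[x_j,x_k]$ with $d(z_j,z_k)\leq2\ell$ and of the segments $[x_j,y_j]$. Let $G_0$ be the union of the segments $[y_j,y_k]$ with $d(z_j,z_k)\leq2\ell$. Cutting a minimizing geodesic into pieces of length $\ell$ shows that, in each of $G$ and $G_0$, the length distance between vertices is at most $(1+C\ell)d+C\ell$.

Call the set of $y\in B_d(x,3\ell)$ with $[x,y]\cap\Gamma\neq\emptyset$ the \emph{shadow} of $x$. In polar coordinates at $x\notin\Gamma$, its volume is at most
$$C\int_{\Gamma\cap B_d(x,3\ell)}d(x,z)^{1-n}\,d\mathcal H^{n-1}(z).$$
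The kernel is locally integrable in $x$, and the balls $B_d(z_j,4\ell)$ have bounded overlap. So the expected total volume of the shadows of the $x_j$ is at most $C(\ell)a$. The same argument within $S$, for $\Gamma\cap S$, bounds the expected total area of the shadows of the $y_j$. Also $\Area(\pi(\Gamma))\leq a$. By independence, the expected number of edges of $G\cup G_0$ that meet $\Gamma$ is at most $C(\ell)a$. If $a_0$ is small, Markov's inequality gives a choice of points for which no edge meets $\Gamma$ and both shadow totals are at most $C(\ell)a$. Since $G\cup G_0$ is connected and unbounded, it misses $\bar Z$.

Outside a set of area $C(\ell)a$, each point of $S$ is joined to some $y_j$ by a segment of length at most $\ell$ that misses $\bar Z$. By inner regularity, there is a compact union $L$ of $G_0$ and such segments with $\Area(S\setminus L)\leq C(\ell)a$. Cover $L$ by finitely many closed balls of $S$ which are centered on $L$, have radius at most $\ell$, and miss $\bar Z$. Let $D$ be their union. Every point of $D$ is joined to some $y_j$ by a path in $D$ of length at most $C\ell$.

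Choose a smooth $b:S\to[0,1]$ with zero set $D$, and put
$$Y_\tau=\{x\in X\setminus Z:|x|\geq1+\tau b(\pi(x))\}.$$
For small $\tau>0$ this is a manifold with corners containing $G$, with $Y_\tau\cap S=D$ and $\Area(\partial Y_\tau\setminus D)\leq C(\ell)a$. Consider the points of $X$ that are not joined to any $x_j$ by a segment in $Y_\tau$ of length at most $\ell$. They form a bounded set. A segment that misses $S\cup\bar Z$ lies in $Y_\tau$ for all small $\tau$. By the shadow bound and dominated convergence, this set therefore has volume at most $C(\ell)a$ once $\tau$ is small.

Let $\varrho$ be the length distance in $Y_\tau$ from $G\cup D$. The set $\{\varrho>\ell\}$ is bounded and has volume at most $C(\ell)a$. The coarea formula gives $t\in(\ell,2\ell)$ with $\mathcal H^{n-1}(\{\varrho=t\})\leq C(\ell)a$. Then $Y=\{\varrho\leq t\}$ satisfies $Y\cap S=D$ and the required measure bounds. It contains $G\cup D$ and a shortest path from each of its points to $G\cup D$. Hence each point of $Y$ is within $\hat d_Y$-distance $C\ell$ of some $x_j$. The distance bounds in $G$ and $G_0$ now give those for $Y$ and $D$, provided $C\ell\leq\eps$.
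\end{proof}

\end{document}
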